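\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Ro}{\mathring{R}}
\newcommand{\tg}{\tilde g}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Sharp conditions for uniqueness of tangent cones]{Sharp Ricci curvature conditions for uniqueness of tangent cones at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

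\begin{abstract}
Suppose that one tangent cone at infinity of a complete $n$-manifold is an $n$-dimensional Ricci-flat cone with smooth cross-section. We determine which bounds on the Ricci curvature force it to be the only one. For nonincreasing $\kappa$, the lower bound $\Ric\geq-\kappa(\log r)\,r^{-2}$ does so exactly when $\int^\infty\tau\,\kappa(\tau)\,d\tau<\infty$, and the two-sided bound $|\Ric|\leq\kappa(\log r)\,r^{-2}$ does so exactly when $\int^\infty\kappa<\infty$. Sufficiency holds for $n\geq3$ and necessity for $n\geq5$.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

A tangent cone at infinity of a complete manifold $(M^n,g)$ is a pointed Gromov-Hausdorff limit of rescalings $(M,R_i^{-2}g,x_0)$ with $R_i\to\infty$. When $\Ric\geq0$ and the volume growth is Euclidean, such limits exist and are metric cones, \cite{ChC1}, but different sequences can give different cones, \cite{P}, \cite{CN}. Colding and Minicozzi, \cite{CM}, proved that this cannot happen when $M$ is Ricci-flat and one of the cones has a smooth cross-section. That cone is then Ricci-flat as well.

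We keep this assumption on the cone and determine how far the Einstein equation on $M$ can be relaxed. Let $r$ be the distance to $x_0$ and let $\kappa\geq0$ be a nonincreasing function on a half-line.

\begin{Thm}[Uniqueness at $\infty$]\label{t:main}
Let $M^n$ be complete, $n\geq3$. Suppose that one tangent cone at infinity is the cone $C(N)$, based at its vertex, over a closed connected manifold $(N^{n-1},g_0)$ with $\Ric_{g_0}=(n-2)\,g_0$. Assume that one of the following holds, where the curvature bound is only required outside a compact set:
\begin{enumerate}
\item[(a)] $\Ric\geq-\kappa(\log r)\,r^{-2}$ and $\int^\infty\tau\,\kappa(\tau)\,d\tau<\infty$.
\item[(b)] $|\Ric|\leq\kappa(\log r)\,r^{-2}$ and $\int^\infty\kappa(\tau)\,d\tau<\infty$.
\end{enumerate}
Then $(M,R^{-2}g,x_0)$ converges to $C(N)$ as $R\to\infty$.
\end{Thm}

The uniqueness theorem of \cite{CM} is the case $\kappa=0$ of (b). Neither integral condition can be weakened at all:

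\begin{Thm}[Sharpness]\label{t:sharp}
Let $n\geq5$. If the integral in (a), respectively (b), diverges, then there is a complete $M^n$ that satisfies the curvature bound in (a), respectively (b), outside a compact set and has a continuum of non-isometric tangent cones at infinity. Each of them is an $n$-dimensional Ricci-flat cone with smooth cross-section.
\end{Thm}

For $\kappa=\tau^{-\alpha}$, the threshold is $\alpha>2$ in (a) and $\alpha>1$ in (b). In particular, the usual notion of asymptotically nonnegative Ricci curvature, a lower bound with $\int^\infty\kappa<\infty$, does not give uniqueness.

The assumptions on the cone are also needed. With $\Ric\geq0$, a smooth cone that is not Ricci-flat can be one of many tangent cones, \cite{P}, \cite{DZ}, and so can a flat cone with a singular edge, \cite{CN}. Hattori, \cite{Ha}, found a Ricci-flat $4$-manifold that has $\RR^3$ among infinitely many tangent cones, so the dimension matters too. We prove no rate of convergence, and we do not treat local tangent cones.

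The use of the {\L}ojasiewicz inequality for uniqueness goes back to Simon, \cite{S}. For Ricci-flat manifolds, Cheeger and Tian, \cite{ChT}, proved uniqueness under integrability and quadratic curvature decay, and \cite{CM} removed both assumptions. Donaldson and Sun, \cite{DS}, allow singular cross-sections in the K\"ahler case. The closest results that we know without the Einstein equation are due to Liu and to Huang and Ozuch. Liu, \cite{Li}, showed that a K\"ahler manifold with $\Ric\geq0$, Euclidean volume growth, quadratic curvature decay and a Ricci-flat tangent cone is itself Ricci-flat. Huang and Ozuch, \cite{HO}, proved uniqueness in dimension five when $|\Ric|=o(r^{-2})$ and one cone splits off a line.

\subsection{Proving uniqueness}
Put $\tau=\log r$. At scale $\tau$, the cross-section of $M$ is described by a point $\xi$ in the space of infinitesimal Einstein deformations of $N$. We will show that, up to isometries of $N$, this point obeys an equation of the form
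\begin{equation}\label{e:model}
\xi''+(n-2)\,\xi'\approx-2\,\nabla f(\xi)+\text{forcing},
\end{equation}
where $f$ is the reduced Einstein-Hilbert functional. The forcing is essentially the scale invariant integral of the Ricci curvature of $M$ at that scale.

In case (b) the forcing is of size $\kappa$. In case (a) there is no upper bound on the curvature. However, positive Ricci curvature at scale $\tau$ makes the volume density smaller than that of $C(N)$. The deficit has to be recovered at larger scales, and negative Ricci curvature can supply at most $\int_\tau^\infty\kappa$. This explains the extra factor of $\tau$ in (a). In both cases the forcing has a monotone integrable bound, and the {\L}ojasiewicz inequality shows that $\xi$ travels only a short distance.

From \cite{C2} and \cite{CM} we take the monotone quantity built from the Green's function and the idea of comparing it with the Einstein-Hilbert functional. Reduced equations like \eqref{e:model} appear for minimal surfaces in Adams and Simon, \cite{AS}. For forced gradient flows, compare Huang and Tak\'a\v c, \cite{HT}. The examples adapt the slowly varying cones of Perelman, \cite{P}, and of Colding and Naber, \cite{CN}.

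\subsection{The main technical difficulties}
First, in \cite{CM} the distance to a cone is bounded by the square root of the drop in the monotone quantity, and these square roots are summed. Here that drop is only controlled up to $\kappa$, and $\sqrt\kappa$ need not be integrable in either case. This is why we need \eqref{e:model}, with errors that are quadratic in the deviation from a cone.

Second, in case (a) the rescalings need not converge even in $C^0$. We therefore compare $M$ with smooth metrics on $N$ through maps built from eigenfunctions, and use only integral identities. The lower Ricci bound enters through the positivity of one tensor in the Bochner formula.

\subsection{Conventions}
We write $m=n-1$, $V=\Vol(N)$ and $\Delta=\tr\nabla^2$. The action of curvature on symmetric $2$-tensors is $\Ro$, with $\Ro g=\Ric$. Constants $c,C>0$, including those in $O(\cdot)$, may depend on $M$, $N$ and $\kappa$, but not on the scale.

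We use the following known consequences of a lower Ricci bound. They are local, and we apply them on balls of radius at most $r(x)/2$ about points $x$ far from $x_0$.
\begin{itemize}
\item Volume doubling, the Poincar\'e and Sobolev inequalities, and the mean value and weak Harnack inequalities, \cite{SC}; the segment inequality, \cite[Theorem 2.11]{ChC1}.
\item The gradient estimate, \cite{CY}. Applied also to the Dirichlet Green's function, it gives $|\nabla\phi|(x)\leq C\sup_{B_\rho(x)}(\rho^{-1}|\phi|+\rho\,|\Delta\phi|)$.
\item Along a noncollapsed Gromov-Hausdorff convergent sequence, volumes converge, \cite{C1}, and bounded sequences in $W^{1,2}$ are locally precompact in $L^2$. Lipschitz functions on the limit can be approximated with converging energies. For uniformly convergent functions with bounded Laplacians, the equations pass to the limit and the inner products of the gradients converge locally in $L^2$. See \cite{ChC2}, \cite{Ho}.
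\end{itemize}

\section{The proof of uniqueness}\label{s:proof}

This section proves Theorem \ref{t:main} assuming four properties, (1)--(4), which are listed in Subsection \ref{ss:charts} and proved in Sections \ref{s:reduce}--\ref{s:exist}. After adding $e^{-\tau}$ to $\kappa$, we may assume that $\kappa>0$.

\subsection{Almost monotonicity}
In both cases $\int^\infty\kappa<\infty$. Hence there is a convex function $\ell$ with $\ell(0)=0$, $\ell'(0)=1$ and $\ell'$ bounded, such that $\Ric\geq-m\,\ell''(r)/\ell(r)$. The volume density in polar coordinates at $x_0$, divided by $\ell^{m}$, is nonincreasing along each ray.

Let $R_i$ be a sequence that gives the tangent cone $C(N)$. Volume convergence gives $\Vol(B_{R_i}(x_0))\geq cR_i^n$, so this quotient stays bounded below on a set of rays of positive measure. Integrating along those rays shows that $B_R(x_0)$ has capacity at least $cR^{n-2}$. Thus $M$ has a minimal positive Green's function $G$ with pole $x_0$, and
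\begin{equation}\label{e:cap}
\min_{\{r=R\}}G\leq C\,R^{2-n}.
\end{equation}
For $R=R_i$, the Harnack inequality gives the same bound for the maximum, so $G\to0$ at infinity. The function $G_0=\int_r^\infty\ell^{-m}$ is subharmonic away from $x_0$, so $G\geq c\,G_0$. It follows that $b=G^{1/(2-n)}$ is proper and $b\leq Cr$. The gradient estimate then gives $|\nabla b|\leq C$.

We work on $M\setminus\{x_0\}$ with
\[
\tg=b^{-2}g,\qquad t=\log b,\qquad X=\nabla t,\qquad w=|X|^2,\qquad H=\Hess t .
\]
From now on derivatives, norms and the measure $\mu$ (omitted from integrals over $M$) refer to $\tg$. Distances and balls refer to $g$. Let $P$ be the Ricci tensor of $g$. The conformal change formulas give
\begin{equation}\label{e:structure}
\begin{gathered}
\Delta t=0,\qquad \Ric_{\tg}=P+(m-1)\,(H+w\,\tg-dt\otimes dt),\\
\cL_Xg=2w\,g+2b^2H .
\end{gathered}
\end{equation}
We have $w\leq C$ and, for large $t$, $P\geq-\kappa_1(t)\,\tg$, where $\kappa_1(\tau)=C\kappa(\tau-C)$. In case (b), also $P\leq\kappa_1(t)\,\tg$. The analytic facts listed above carry over to $\tg$ because
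\[
\Delta_g\big(b^{\frac{2-n}{2}}\phi\big)=b^{-\frac{n+2}{2}}\big(\Delta\phi-\tfrac{(n-2)^2}{4}\,w\,\phi\big).
\]

The flux $\int_{t=\tau}|\nabla t|$ does not depend on $\tau$. We multiply $G$ by a constant to make it equal to $V$. Following \cite{C2}, set $A(\tau)=\int_{t=\tau}|\nabla t|^3$. By the coarea formula,
\begin{equation}\label{e:coarea}
\int\phi(t)\,w=V\int\phi\,d\tau,\qquad\int\phi(t)\,w^2=\int\phi\,A\,d\tau .
\end{equation}
The Bochner formula and \eqref{e:structure} give $\Delta w-(m-1)Xw=2|H|^2+2P(X,X)$. Testing with functions of $t$, we get, in the sense of distributions,
\[
A''-(m-1)A'\geq2\,t_*(|H|^2\mu)-2V\kappa_1 .
\]
Since $A$ is bounded, we can multiply by $e^{-(m-1)\tau}$ and integrate to infinity. This gives
\[
-A'(\tau)\geq2\int_{t>\tau}e^{(m-1)(\tau-t)}|H|^2-2V\kappa_1(\tau).
\]
In particular, $A$ has a limit $A_\infty$. Define
\[
v=A-A_\infty,\qquad y=v+(2V+1)\int_\tau^\infty\kappa_1,\qquad D(\tau)=y(\tau-2)-y(\tau+2).
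\]
Then $y$ decreases to zero, $|v'|\leq-Cy'$, and
\begin{equation}\label{e:D}
\int_{|t-\tau|\leq1}|H|^2\leq C\,D(\tau),\qquad\kappa_1(\tau-1)\leq D(\tau).
\end{equation}
Finally, set $\Lambda(\tau)=\int_{\tau-4}^\infty\kappa_1$ in case (a) and $\Lambda(\tau)=\kappa_1(\tau-4)$ in case (b). This function is positive, nonincreasing and integrable. Moreover,
\begin{equation}\label{e:Lambda}
\int_{\tau-4}^{\tau+4}\kappa_1\leq C\Lambda(\tau),\qquad\text{and}\qquad v\geq-C\Lambda\ \text{ in case (a)}.
\end{equation}

\subsection{Asymptotic convergence}
Let $\Theta(\tau)$ be the pointed Gromov-Hausdorff distance between the closed balls of radius $2$ in $(M,e^{-2\tau}g,x_0)$ and in $C(N)$. It is continuous in $\tau$.

\begin{Lem}\label{l:asym}
We have $A_\infty=V$. If $\tau_i\to\infty$ and $\Theta(\tau_i)\to0$, then $t-\log r\to0$ uniformly on $\{|\log r-\tau_i|\leq S\}$ for each $S$, and $(M,e^{-2\tau_i}g,x_0)$ converges to $C(N)$.
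\end{Lem}

\begin{proof}
Rescale distances and $b$ by $e^{-\tau_i}$. By an annulus we mean a set $\{\rho\leq r\leq R\}$ with $\rho$ and $R$ independent of $i$. We pass to subsequences freely.

\emph{Step 1.} Every point outside the unit ball is joined to the unit sphere by a radial geodesic. Thus annuli are uniformly noncollapsed, and any two of their points are joined by a chain of boundedly many small balls. By \eqref{e:cap} and the Harnack inequality, $b/r$ is bounded below on each annulus. Inside the unit ball, this bound is independent of $\rho$ once $i$ is large.

Hence $\int|H|^2\to0$ on each annulus, by \eqref{e:D}. Since $|\nabla w|\leq C|H|$, the Poincar\'e inequality shows that $w$ converges in $L^2$ to a constant $c^2$. On the punctured unit ball of $C(N)$, the limit $b_\infty$ of $b$ is smooth, is comparable to $r$, and has gradient of length $c$. Integrating along rays gives $b_\infty\leq cr$. Following the gradient of $b_\infty$ down to the vertex gives $b_\infty\geq cr$ near the vertex. By the maximum principle, the level sets of $b$ with small values lie in this region. The first identity in \eqref{e:coarea} now gives $c^{2-n}V=V$, so $c=1$. The second gives $A_\infty=V$.

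\emph{Step 2.} Fix a small annulus on which $b/r\to1$, and let $a_i$ be the minimum of $G/G_0$ on its inner boundary. Outside that sphere, $G-a_iG_0$ is nonnegative and superharmonic. After rescaling it tends to zero on the small annulus, because $r^{n-2}G_0$ has a positive limit. By the weak Harnack inequality it tends to zero in $L^1$ on every annulus further out, and so uniformly by the gradient bound. Thus $b/r\to1$ on every annulus.

\emph{Step 3.} Fix $S>0$ and then a small $\rho>0$. The flow $x\mapsto x_\sigma$ of $X$ preserves $\mu$, and $\partial_\sigma t(x_\sigma)=w$ is bounded. Set $W=\{\rho\leq b\leq6\}$, $W'=\{\rho\leq e^{-S}b\leq6\}$ and
\[
d_\sigma(x,x')=\min\{e^{-\sigma}d(x_\sigma,x'_\sigma),\rho^2\}.
\]
Where the truncation is inactive, \eqref{e:structure} bounds $|\partial_\sigma d_\sigma|$ by the integral of $|w-1|+|H|$ over a short minimal geodesic from $x_\sigma$ to $x'_\sigma$. These geodesics stay in a fixed annulus. Step 1 and the segment inequality therefore give
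\[
\int_W|t(x_S)-t(x)-S|\to0,\qquad\int_{W\times W}|d_S-d_0|\to0 .
\]
The first statement also holds for the backward flow from $W'$.

After removing from $W$ a set of measure $o(1)$, both $|t(x_S)-t(x)-S|$ and $\int_W|d_S-d_0|(x,\cdot)$ are uniformly $o(1)$. By noncollapsing, the remaining set and its image are $o(1)$-dense in $W$ and $W'$. If $x,x'$ remain, there is $x''$ at distance $o(1)$ from $x'$ such that $d_S-d_0=o(1)$ at both $(x,x'')$ and $(x',x'')$. Thus $d_S-d_0=o(1)$ at $(x,x')$.

Now subdivide minimal geodesics into short pieces, crossing the ball of radius $2\rho$ about $x_0$ in one step. This shows that $x\mapsto x_S$ gives a $(C\rho+o(1))$-approximation between the balls of radius $2$ for $d$ and for $e^{-S}d$. Hence $\Theta(\tau_i+S)\to0$ for every $S$.
\end{proof}

We call a scale $\tau$ \emph{good} if $\tau\geq\delta_0^{-1}$ and $\Theta(\tau)\leq\delta_0$. The constant $\delta_0>0$ will be decreased finitely many times. By Lemma \ref{l:asym} and the maximum principle, $|t-\log r|\leq1/100$ on $\{|t-\tau|\leq1\}$ at a good scale. We also have
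\begin{equation}\label{e:w}
\int_{|t-\tau|\leq1/3}(w-1)^2\leq C\,(D+v^2).
\end{equation}
Indeed, if $\bar w$ is the mean of $w$ on this slab, then $\int(w-\bar w)^2\leq CD$ by the Poincar\'e inequality. By \eqref{e:coarea},
\[
(\bar w-1)\int w=\int w(w-1)-\int(w-\bar w)^2=O(|v|+D).
\]

\subsection{Charts and their four properties}\label{ss:charts}
Let $K$ be the finite dimensional space of trace-free, divergence-free tensors $k$ on $(N,g_0)$ with $\Delta k+2\Ro k=0$. The compact group $\cG$ of isometries of $N$ acts orthogonally on $K$.

In Section \ref{s:reduce} we define metrics $g_k$ on $N$, for small $k\in K$, and a $\cG$-invariant analytic function $f(k)$ that vanishes at $0$ together with its gradient and Hessian. The {\L}ojasiewicz inequality, \cite{L}, gives $\alpha\in(\frac12,1)$ such that
\begin{equation}\label{e:Loj}
|f|^\alpha\leq|\nabla f|\quad\text{near }0 .
\end{equation}
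In Section \ref{s:exist} we fix $T\leq1/40$, the reciprocal of an integer. We call $\tau$ \emph{regular} if every $\tau+jT$ with $j$ an integer is a regular value of $t$. Almost every $\tau$ is regular.

Fix a good scale $\tau$, and subtract $\tau$ from $t$. Given a map $\Phi$ from $\Sigma=\{|t|\leq4T\}$ to $(N,g_k)$, let $\Delta\Phi$ be its tension field and set
\[
\Gamma^{\alpha\beta}=\ip{\nabla\Phi^\alpha}{\nabla\Phi^\beta},\qquad a=\Gamma-g_k^{-1}\circ\Phi,\qquad q=d\Phi(X),\qquad\Psi=(t,\Phi).
\]
A \emph{chart} at scale $\tau$ is a triple $(\Phi,k,\eta)$, with $\Phi$ of class $C^3$ and $|k|+\eta$ small, such that $D(\tau)+v(\tau)^2\leq\eta^2$ and
\[
|d\Phi|+|\Delta\Phi|\leq C_0,\qquad\int_\Sigma\big(|a|^2+|q|^2+|\nabla q|^2+|\Delta\Phi|^2\big)\leq C_0\,\eta^2 .
\]
Here $C_0$ is a fixed constant that comes from Section \ref{s:exist}.

To each chart we will attach a number $s\geq0$ and $C^1$ curves $\xi,p:[0,T]\to K$. With $E=s+\eta^2$, they have the following properties.
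\begin{enumerate}
\item Suppose that $\tau_i\to\infty$ and $|k_i|+\eta_i\to0$. Then a subsequence of the $\Psi_i$ converges to a length preserving homeomorphism from the limit of the slabs $(\{|t|<3T\},\tg)$ onto $(-3T,3T)\times(N,g_0)$.
\item We have $|\xi-k|\leq C\eta$ and $|p|+|p'|\leq C\sqrt D$. Moreover,
\[
\xi'=2p+\cL_Y\xi+O(E),\qquad p'=-(m-1)\,p-B\,\nabla f(\xi)+O(E),
\]
where $Y(\sigma)$ is a Killing field of $g_0$ with $|Y|\leq C\eta$, and $B(\sigma)$ is a linear map with $|B-I|\leq C(|k|+\eta)$.
\item Take a chart at scale $\tau$ and a second one, marked with a bar, at scale $\tau+T$. Then $(\bar\xi(0),\bar p(0))$ is within $C(E+\bar E)$ of the $\cG$-orbit of $(\xi(T),p(T))$.
\item If $\tau_i\to\infty$ are regular and $\Theta(\tau_i)\to0$, then a subsequence carries charts with $|k_i|+\eta_i\to0$ and, for a constant $C$ independent of $i$,
\[
E+|v|\leq C\,\big(D+\Lambda+|f(\xi(0))|\big).
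\]
\end{enumerate}

By \eqref{e:Loj}, $|f|=o(|\nabla f|)$ at $0$. So (4) implies, by contradiction, that for each $\epsilon_0>0$ there are $\delta_1$ and $C_1$ such that every large regular scale with $\Theta\leq\delta_1$ carries a chart with
\begin{equation}\label{e:goodchart}
|k|+\eta\leq\epsilon_0,\qquad E+|v|\leq C_1(D+\Lambda)+\epsilon_0\,|\nabla f(\xi(0))| .
\end{equation}

\subsection{A Lyapunov function}

\begin{Pro}\label{p:stay}
There is $\epsilon_0>0$ with the following property. Suppose that the scales $\tau_j=\tau_0+jT$, $0\leq j\leq J$, carry charts satisfying \eqref{e:goodchart}. Then
\[
\max_j\,(|k_j|+\eta_j)\leq|k_0|+o(1),
\]
where $o(1)$ tends to zero as $\tau_0\to\infty$ for fixed $C_1$, uniformly in $J$.
\end{Pro}

\begin{proof}
Define the $\cG$-invariant functions
\[
e=|\nabla f(\xi)|+|p|,\qquad\mathcal H=f(\hat\xi)+|p|^2,\qquad\text{where }\hat\xi=\xi+\tfrac{2}{m-1}\,p .
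\]
Since $\cL_Yp=O(\eta^2)$, property (2) gives $\hat\xi'=-\frac2{m-1}B\nabla f(\xi)+\cL_Y\hat\xi+O(E)$. Since $\Hess f(0)=0$, we have $\nabla f(\hat\xi)=\nabla f(\xi)+O(\epsilon_0|p|)$. Thus
\[
\mathcal H'\leq-\tfrac2{m-1}|\nabla f(\xi)|^2-2(m-1)|p|^2+2|p|\,|\nabla f(\xi)|+C\epsilon_0e^2+CEe .
\]
The quadratic form made of the first three terms is negative definite. Hence, for small $\epsilon_0$, we have $\mathcal H'\leq-ce^2+CE^2$. Also, $e$ and $|\xi|$ change at a rate at most $C(e+E)$.

Let the subscript $j$ denote values at $\sigma=0$ in the $j$-th chart. Integrating over $[0,T]$ and using (3), we get
\begin{align*}
\mathcal H_{j+1}-\mathcal H_j&\leq-c\,e_j^2+C(E_j+E_{j+1})^2,\\
e_{j+1}+\big||\xi_{j+1}|-|\xi_j|\big|&\leq C(e_j+E_j+E_{j+1}).
\end{align*}
These constants do not depend on $\epsilon_0$ or $C_1$. Put $D_j=y(\tau_j-4)-y(\tau_j+4)$ and $\Lambda_j=\Lambda(\tau_j)$, and fix $\epsilon_0$ small. From here on constants may depend on $C_1$. Inserting \eqref{e:goodchart} and absorbing the terms with $\epsilon_0$ gives
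\begin{equation}\label{e:step}
\begin{aligned}
\mathcal H_{j+1}-\mathcal H_j&\leq-c\,e_j^2+C(D_j^2+\Lambda_j^2),\\
\big||\xi_{j+1}|-|\xi_j|\big|&\leq C(e_j+D_j+\Lambda_j).
\end{aligned}
\end{equation}
In the same way, the second equation in (2) gives $e_j\leq C(\sqrt{D_j}+\Lambda_j)$. In particular, $e_j$, $E_j$ and $\eta_j$ are uniformly $o(1)$.

To absorb $D_j^2$, define
\[
W_j=\sum_{i=-4/T}^{4/T-1}(v|v|)(\tau_j+iT).
\]
Then $W_{j+1}-W_j=(v|v|)(\tau_j+4)-(v|v|)(\tau_j-4)$. On $[\tau_j-4,\tau_j+4]$ we have $|v|\leq C(e_j+D_j+\Lambda_j)$, by \eqref{e:goodchart}. By \eqref{e:Lambda}, the difference $v(\tau_j-4)-v(\tau_j+4)$ equals $D_j+O(\Lambda_j)$. If it is nonnegative, use that $x|x|-x'|x'|\geq\frac12(x-x')^2$ for $x\geq x'$. If it is negative, then $D_j\leq C\Lambda_j$. Either way,
\[
W_{j+1}-W_j\leq-\tfrac14D_j^2+C\Lambda_j(\Lambda_j+e_j).
\]
Let $U_j=e_j+D_j$, and let $F_j$ be $\mathcal H_j$ plus a large multiple of $W_j$. By \eqref{e:step} and \eqref{e:Loj},
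\begin{equation}\label{e:F}
F_{j+1}\leq F_j-c\,U_j^2+C\Lambda_j^2,\qquad|F_j|^\alpha\leq C(U_j+\Lambda_j).
\end{equation}

Now set $\varphi(F,\Lambda)=\int_0^F(|x|^\alpha+\Lambda)^{-1}dx$, which is increasing in $F$. We claim that
\[
\varphi(F_{j+1},\Lambda_j)-\varphi(F_j,\Lambda_j)\leq-c\,U_j+C\Lambda_j .
\]
Let $F^*$ be the upper bound for $F_{j+1}$ in \eqref{e:F}. If $F^*\geq F_j$, then $U_j\leq C\Lambda_j$, and the claim follows because the integrand is at most $\Lambda_j^{-1}$. If $F^*<F_j$, it follows because the integrand is at least $c/(U_j+\Lambda_j)$ on $[F^*,F_j]$.

Since $\frac12<\alpha<1$, we have $|\varphi|\leq C|F|^{1-\alpha}$ and $|\partial_\Lambda\varphi|\leq C\Lambda^{1/\alpha-2}$. As $\Lambda_j$ is monotone, summing gives
\[
\sum_{j<J}U_j\leq C\Big(\max_j|F_j|^{1-\alpha}+\Lambda_0^{1/\alpha-1}+\sum_j\Lambda_j\Big)=o(1).
\]
The proposition now follows from \eqref{e:step} and $|\xi_j-k_j|\leq C\eta_j$.
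\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem \ref{t:main} assuming (1)--(4)]
By Lemma \ref{l:asym}, it suffices to show that $\Theta(\tau)\to0$. Take $\epsilon_0$ from Proposition \ref{p:stay} and the corresponding $\delta_1$. Suppose that $\limsup\Theta>\delta$ for some $\delta\in(0,\delta_1]$. Choose regular scales $\tau_i\to\infty$ with $\Theta(\tau_i)\to0$, and let $\tau_i^*$ be the first scale after $\tau_i$ at which $\Theta=\delta$. Lemma \ref{l:asym} gives $\tau_i^*-\tau_i\to\infty$.

Pass to a subsequence and use the charts from (4) at $\tau_i$. At the other scales $\tau_i+jT\leq\tau_i^*$, use charts satisfying \eqref{e:goodchart}. Proposition \ref{p:stay} shows that $|k|+\eta\to0$ uniformly over all of these charts.

Rescale at $\tau_i^*$ and pass to a limit. The slabs in (1) overlap and cover $\{0<b<1\}$. So in the limit this set, with the metric $\tg$, is the product $(-\infty,0)\times N$. With the metric $g=b^2\tg$, it is the punctured unit ball of $C(N)$. Since $b$ and $r$ are comparable, the base point is the vertex. Hence $\Theta(\tau_i^*-2)\to0$. Lemma \ref{l:asym} then gives $\Theta(\tau_i^*)\to0$, a contradiction.
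\end{proof}

\section{The reduced Einstein-Hilbert functional}\label{s:reduce}

For a metric $\bar g$ on $N$, set
\[
Z(\bar g)=\Ric_{\bar g}-(m-1)\,\bar g,\qquad\cE(\bar g)=\int_N\tr Z+2(m-1)\Vol(\bar g).
\]
The gradient of $\cE$ is $-Z+\frac12(\tr Z)\,\bar g$. Up to a term $O(|Z||h|)$, the linearization of $Z$ is
\[
Lh=-\tfrac12\Delta h-\Ro h+\Sym\nabla\dv h-\tfrac12\nabla^2\tr h .
\]
Its formal adjoint is
\[
L^*\psi=-\tfrac12\Delta\psi-\Ro\psi+\Sym\nabla\dv\psi-\tfrac12(\dv\dv\psi)\,\bar g .
\]
At $g_0$, every weak solution $h\in L^2$ of $Lh=0$ has the form
\begin{equ}\end{equ}
\begin{equation}\label{e:kernel}
h=k+\cL_Yg_0,\qquad k\in K,\quad Y\in W^{1,2}.
\end{equation}
Indeed, after subtracting a Lie derivative, $\dv h=0$. The trace of the equation is then $(\Delta+m-1)\tr h=0$, so $\tr h=0$ by the Lichnerowicz eigenvalue bound; compare \cite[Chapter 12]{Be}.

If $K=0$, we take $f=0$ and $\xi=p=0$, and there is nothing more to construct. Otherwise $N$ does not have constant curvature, so $m\geq3$. We work in a H\"older space of large fixed order, so that all objects below have as many derivatives as we use.

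\subsection{The reduction}
The first lemma is the standard Lyapunov-Schmidt reduction; compare \cite{K}, \cite{CM}.

\begin{Lem}\label{l:LS}
There is a $\cG$-equivariant analytic family $g_k=g_0+k+O(|k|^2)$, for small $k\in K$, such that $f(k)=\cE(g_k)-\cE(g_0)$ satisfies
\begin{equation}\label{e:Z}
Z(g_k)=-I_k\,\nabla f(k).
\end{equation}
Here $I_k$ is a linear map from $K$ to symmetric tensors that depends analytically on $k$, and $I_0$ is the inclusion.
\end{Lem}

\begin{proof}
Let $\mathcal T(\bar g)$ be the gradient of $\cE$ for the fixed $L^2(g_0)$ inner product, and let $\mathcal S$ be the space of divergence-free tensors orthogonal to $K$. The linearization of $\mathcal T$ at $g_0$ is $h\mapsto-Lh+\frac12(\tr Lh)\,g_0$. It is symmetric and vanishes on $K$ and on Lie derivatives, so it takes values in $\mathcal S$. By \eqref{e:kernel}, it is injective on $\mathcal S$.

It is also onto $\mathcal S$. We have $\tr L(\phi g_0)=-(m-1)(\Delta+m)\phi$, and $\Delta+m$ is invertible by Obata's theorem. So we may assume that the right-hand side is trace-free. On trace-free, divergence-free tensors, which it preserves, the operator is $\frac12(\Delta+2\Ro)$, with cokernel $K$.

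The analytic implicit function theorem now gives a unique small solution $g_k\in g_0+k+\mathcal S$ of $\mathcal T(g_k)\perp\mathcal S$. Uniqueness gives equivariance. We have
\[
\mathcal T(g_k)=\nabla f(k)+\cL_Yg_0,
\]
with $Y$ orthogonal to the Killing fields. By diffeomorphism invariance, $\mathcal T(g_k)$ is orthogonal to every $\cL_{Y'}g_k$. Restricted to $Y'$ orthogonal to the Killing fields, this is a linear equation for $Y$. It is a small perturbation of the uniquely solvable equation $\dv\cL_Yg_0=0$. So $Y$ is a linear function of $\nabla f(k)$, with coefficients that are analytic in $k$ and vanish at $k=0$. Since $Z$ is obtained from $\mathcal T$ by an invertible pointwise linear map, \eqref{e:Z} follows.
\end{proof}

Since $K$ is in the kernel of the linearization, $\nabla f$ and $\Hess f$ vanish at $0$. We write $|Z|$ for $|\nabla f(k)|$, which is comparable to each norm of $Z(g_k)$ that we use.

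\subsection{Test tensors}
The next lemma gives a space of tensors that separates $\xi$ from all other modes, up to errors of size $|Z|$. Operators and integrals refer to $g_k$.

\begin{Lem}\label{l:test}
There are linear maps $c\mapsto\psi_k(c)$ from $K$ to symmetric tensors, equivariant and smooth in $k$, with $\psi_0(c)=c$ and
\begin{equation}\label{e:dual}
\int_N\ip{\psi_k(c)}{\partial_{c'}g_k}=\ip{c}{c'}.
\end{equation}
For $|c|\leq1$ and $\psi=\psi_k(c)$, the following hold.
\begin{enumerate}
\item[(i)] $\tr\psi$ and $\dv\dv\psi$ are $O(|Z|)$.
\item[(ii)] $L^*\psi=\psi_k(c')+O(|Z|)$ for some $c'\in K$ with $|c'|\leq C$.
\item[(iii)] For each linear functional $\lambda$ on continuous $1$-forms, there is a Killing field $Y$ of $g_0$, independent of $c$, with $|Y|\leq C\|\lambda\|$ and
\[
\lambda(\dv\psi)=\ip{\cL_Yk}{c}+O(|Z|\,\|\lambda\|).
\]
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\mathcal D=\Delta_L+2(m-1)$, where $\Delta_L$ is the Lichnerowicz Laplacian on functions, $1$-forms or symmetric $2$-tensors. On $2$-tensors, $\mathcal D=\Delta+2\Ro+O(|Z|)$. For $j=0,1,2$, let $\cK_k^j$ be the spectral subspace of $\mathcal D$ on $j$-tensors that continues its kernel at $k=0$.

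The commutators of $\Delta_L$ with $\tr$, $\dv$ and $\Sym\nabla$ have coefficients that are linear in $\nabla\Ric$. By the contour integral formula for spectral projections, these three operators therefore map the spaces $\cK_k^j$ to one another up to errors $O(|Z|)$.

With $\Pi$ the projection to $\cK_k^0$, define
\begin{align*}
K_k&=\{\psi\in\cK_k^2:\ \Pi\tr\psi=\Pi\dv\dv\psi=0\},\\
\mathcal Y_k&=\{\beta\in\cK_k^1:\ \Pi\dv\beta=0\}.
\end{align*}
The defining maps are onto at $k=0$. Indeed, for $\phi\in\cK_0^0$ we have $\dv d\phi=-2(m-1)\phi$. The map $(\tr,\dv\dv)$ sends $\phi g_0$ and $\nabla^2\phi$ to
\[
(m,\,-2(m-1))\,\phi\qquad\text{and}\qquad(-2(m-1),\,2(m-1)^2)\,\phi,
\]
which are independent since $m\neq2$. So $K_k$ and $\mathcal Y_k$ vary smoothly with $k$.

The space $\mathcal Y_0$ consists of the coclosed solutions of $(\Delta+\Ric)\beta=0$, that is, of the Killing fields. If $\psi\in K_0$, then $\dv\psi$ is a Killing field and is orthogonal to all Killing fields. Hence $K_0=K$, and \eqref{e:dual} defines an isomorphism $\psi_k:K\to K_k$.

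Property (i) is now clear, and $\dv\psi\in\mathcal Y_k+O(|Z|)$. Next,
\[
L^*\psi=-\tfrac12\mathcal D\psi+\Sym\nabla\dv\psi+O(|Z|)
\]
lies in $\cK_k^2+O(|Z|)$. Its trace and double divergence are $O(|Z|)$, by (i) and the identity $\dv\dv\Sym\nabla\beta=(\Delta+m-1)\dv\beta+O(|Z|)$. This gives (ii).

Finally, the Killing fields of $g_0$ pair nondegenerately with $\mathcal Y_k$. Choose $Y$ so that $\lambda(\beta)=-2\int_N\beta(Y)$ on $\mathcal Y_k$. Then $\lambda(\dv\psi)=\int_N\ip{\psi}{\cL_Yg_k}+O(|Z|\,\|\lambda\|)$. By equivariance $\cL_Yg_k=\partial_{\cL_Yk}\,g_k$, so (iii) follows from \eqref{e:dual}.
\end{proof}

\section{Proving properties (1) and (2)}\label{s:ident}

Fix a chart. Tensors on $N$ are pulled back by $\Phi$ without comment and are contracted with $g_k$. Set $\varrho=|a|+|q|+|w-1|$. By \eqref{e:D} and \eqref{e:w}, $\int_\Sigma(\varrho^2+|H|^2)\leq C\eta^2$. By \eqref{e:coarea}, for bounded $\phi$ supported in $[-4T,4T]$ we have $\int\phi(t)\,w(w-1)=v\int\phi\,dt+O(D)$. Hence
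\begin{equation}\label{e:means}
\begin{aligned}
\int\phi(t)\,(w-1)&=v\int\phi\,dt+O(\eta^2),\\
\int\phi(t)&=(V-v)\int\phi\,dt+O(\eta^2).
\end{aligned}
\end{equation}

\subsection{The Bochner formula}
For a bilinear form $B$ on $M$, let $B^\Phi$ be the tensor $B(\nabla\Phi^\alpha,\nabla\Phi^\beta)$. By \eqref{e:D}, the tensor
\[
S^{\alpha\beta}=\ip{\nabla d\Phi^\alpha}{\nabla d\Phi^\beta}+(P+D\,\tg)(\nabla\Phi^\alpha,\nabla\Phi^\beta)
\]
is \emph{positive semidefinite}. Let $\zeta=(16T^2-t^2)_+$, let $\chi_0$ be the multiple of $\zeta^4$ with $\int\chi_0\,dt=1$, and define
\[
s=\int\chi_0\tr S .
\]
The Bochner formula for maps, \cite{ES}, reads
\[
\tfrac12\Delta\Gamma=\ip{\nabla d\Phi}{\nabla d\Phi}+\Ric_{\tg}^\Phi+\Sym\ip{\nabla\Delta\Phi}{\nabla\Phi}-\Sym\big((\Ro\Gamma)\,\Gamma\big).
\]
Inserting \eqref{e:structure} and $\Gamma=g_k^{-1}+a$ gives
\begin{equation}\label{e:bochner}
\begin{aligned}
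S={}&\tfrac12\Delta a+\Ro a-\Sym\ip{\nabla\Delta\Phi}{\nabla\Phi}+Z\\
&-(m-1)\big(H^\Phi+(w-1)\,g_k\big)+O(\varrho^2+D+|Z||a|).
\end{aligned}
\end{equation}
Taking the trace and integrating by parts against $\chi_0$ shows that $s\leq C$.

We will also use the following integration by parts. If $Y$ is a section of $\Phi^*TN$, $\psi$ is a symmetric tensor on $N$, and $\chi(t)$ is supported in $\Sigma$, then
\begin{equation}\label{e:parts}
\int\chi\,\psi_{\alpha\beta}\ip{\nabla Y^\alpha}{\nabla\Phi^\beta}=-\int\chi\,\dv\psi(Y)+O(\eta\,\|Y\|_{L^2}).
\end{equation}
The omitted terms are products of $Y$ with $a$, $q$ and $\Delta\Phi$.

\subsection{Change of variables}
The map $\Psi$ may be degenerate on a small set. The next lemma shows that it still has multiplicity one, up to a quadratic error.

\begin{Lem}\label{l:cov}
If $\phi$ is continuous on $\RR\times N$ and $|\phi|\leq\zeta^2$, then
\[
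\int\phi\circ\Psi\,\Big(1+\frac{\tr a+w-1}{2}\Big)=\int_{\RR\times N}\phi+O(\eta^2+\eta\sqrt s).
\]
\end{Lem}

\begin{proof}
The Jacobian $J\geq0$ of $\Psi$ is bounded, and $J^2$ is the determinant of the matrix with blocks $w$, $q$, $\Gamma$. Hence $J=1+\frac12(\tr a+w-1)+O(\varrho^2)$, and the set $\{J\leq\frac12\}$ has measure $O(\eta^2)$. Moreover, $|\nabla J^2|\leq C(|\nabla d\Phi|+|H|)$. Let $\theta\in[0,1]$ be a smooth function of $J^2$ that is $0$ for $J\leq\frac14$ and $1$ for $J\geq\frac12$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{e:theta}
\int\zeta^2|\nabla\theta|\leq C(\eta^2+\eta\sqrt s).
\end{equation}

For a function $F$ on $\Sigma$, let $F_*(z)=\sum_{\Psi(x)=z}F(x)$. The map $\Psi$ is proper, and on the support of $\theta$ its differential has a bounded inverse. So $\theta_*$ is $C^1$ and $|\nabla\theta_*|\leq C|\nabla\theta|_*$. By the area formula, $\int\zeta^2|\nabla\theta_*|$ obeys the bound \eqref{e:theta}, and $\int|1_*-\theta_*|\leq C\eta^2$.

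The $L^1$ Poincar\'e inequality holds on $[-4T,4T]\times N$ with the weight $\zeta^2$. To see this, use the ordinary one on $\{|t|\leq T\}$ and integrate outward, in the direction where $\zeta$ decreases. Thus there is a constant $j$ with
\begin{equation}\label{e:mult}
\int\zeta^2\,|1_*-j|\leq C(\eta^2+\eta\sqrt s).
\end{equation}
Since $1_*$ is integer valued, we can take $j$ to be an integer. By \eqref{e:means}, $\int\zeta^2J=V\int\zeta^2dt+O(\eta)$, so $j=1$. The lemma now follows from the area formula.
\end{proof}

\begin{proof}[Proof of (1)]
A subsequence of the $\Psi_i$ converges to a Lipschitz map $\Psi$, which is onto by \eqref{e:mult}. The operator norm of $d\Psi_i$ tends to $1$ in $L^2$. By the segment inequality, $\Psi$ does not increase lengths.

Next, let $F_i$ be bounded $1$-Lipschitz functions that converge to $F$. We have
\[
|\nabla(\theta F_i)_*|\leq\big(\theta\,|d\Psi_i^{-1}|\big)_*+C|\nabla\theta|_* ,
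\]
where $|d\Psi_i^{-1}|$ is the operator norm. By \eqref{e:theta} and \eqref{e:mult}, the right-hand side tends to $1$ in $L^1$ on $\{|t|\leq3T\}$. So a subsequence of $(\theta F_i)_*$ converges in $L^1$ to a $1$-Lipschitz function $\hat F$. By \eqref{e:mult}, $(\theta F_i)_*\circ\Psi_i=F_i$ outside a set of measure $o(1)$. Hence $F=\hat F\circ\Psi$. Taking for $F_i$ truncated distance functions shows that $\Psi$ is injective and that its inverse does not increase lengths.
\end{proof}

\subsection{Integral identities}

\begin{Pro}\label{p:ident}
Let $\chi(t)$ be supported in $[-3T,3T]$ and let $\psi$ be a symmetric tensor on $N$. With constants that depend on their $C^2$ norms,
\begin{equation}\label{e:kin}
\tfrac12\int\chi'\,w\,\ip{\psi}{a}=\int\chi\,\big(\ip{\psi}{H^\Phi}+\dv\psi(q)\big)+O(\eta^2)
\end{equation}
and
\begin{multline}\label{e:tan}
\int\chi\,dt\int_N\ip{\psi}{Z}-\int\chi\,\ip{L^*\psi}{a}+\int\big(\chi'-(m-1)\chi\big)\ip{\psi}{H^\Phi}\\
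+\int\chi\,(w-1)\big(\tfrac12\dv\dv\psi-(m-1)\tr\psi\big)=O(E).
\end{multline}
Furthermore, $|Z|\leq C(s+\eta)$ and
\begin{equation}\label{e:trace}
s+(m-1)^2\,v=f(k)+O(\eta^2+\eta\sqrt s).
\end{equation}
\end{Pro}

\begin{proof}
Since $\cL_X\tg=2H$, we have
\begin{equation}\label{e:Xa}
\nabla_Xa=2\Sym\ip{\nabla q}{\nabla\Phi}-2H^\Phi .
\end{equation}
Also $\int\chi'w\ip{\psi}{a}=-\int\chi\,X\ip{\psi}{a}$, because $\dv X=0$. Together with \eqref{e:parts} for $Y=q$, this gives \eqref{e:kin}.

Now pair \eqref{e:bochner} with $\chi\psi$ and integrate. Since $S\geq0$, the left-hand side is $O(s)$. Integrating by parts twice,
\[
\int\chi\ip{\psi}{\Delta a}=\int\chi\ip{\Delta\psi}{a}+\int\chi''w\ip{\psi}{a}+O(\eta^2).
\]
Put $\beta=\dv\psi$. By \eqref{e:parts}, the term with $\nabla\Delta\Phi$ contributes $\int\chi\,\beta(\Delta\Phi)+O(\eta^2)$, and
\[
\int\chi\,\beta(\Delta\Phi)=-\int\chi'\beta(q)-\int\chi\ip{\nabla\beta}{a}-\int\chi\dv\beta .
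\]
Since $\int_N\dv\beta=0$, Lemma \ref{l:cov} gives
\[
-\int\chi\dv\beta=\tfrac12\int\chi\,(\dv\beta)(\tr a+w-1)+O(E).
\]
The same lemma gives $\int\chi\ip{\psi}{Z}=\int\chi\,dt\int_N\ip{\psi}{Z}+O(|Z|\eta)$. By \eqref{e:kin} applied to $\chi'$,
\[
\tfrac12\int\chi''w\ip{\psi}{a}-\int\chi'\beta(q)=\int\chi'\ip{\psi}{H^\Phi}+O(\eta^2).
\]
Adding these gives \eqref{e:tan} with the extra error $O(|Z|\eta)$. Taking $\psi\in K$ and using \eqref{e:Z} yields $|Z|\leq C(s+\eta)$. So the extra error is $O(E)$.

For \eqref{e:trace}, integrate the trace of \eqref{e:bochner} against $\chi_0$. In the rest of this proof, $\approx$ means equality up to $O(\eta^2+\eta\sqrt s)$. Lemma \ref{l:cov} and \eqref{e:means} give, for $|\phi(t)|\leq C\zeta^2$,
\[
\int\phi\,\tr a\approx\big(2\Vol(g_k)-2V+v\big)\int\phi\,dt .
\]
In particular, $\int\chi_0\,\Delta\tr a=\int\chi_0''w\tr a\approx0$. The term with $\nabla\Delta\Phi$ is $\approx0$ by \eqref{e:parts}.

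Since $\tr H=0$ and $\Psi^*(dt^2+g_k)=\tg+O(\varrho)$, we have $\tr H^\Phi=-H(X,X)+O(\varrho|H|)$. By \eqref{e:coarea},
\[
\int\chi_0\,H(X,X)=-\tfrac12\int\chi_0'\,w^2=O(D).
\]
Finally, $\tr\Ro a=(m-1)\tr a+O(|Z||a|)$. Therefore
\[
s\approx\int_N\tr Z+(m-1)\big(2\Vol(g_k)-2V+v\big)-m(m-1)\,v=f(k)-(m-1)^2v .\qedhere
\]
\end{proof}

\subsection{The equation of motion}
Fix a smooth $\chi$ supported in $[-T,T]$ with $\int\chi\,dt=1$, and let $\chi_\sigma=\chi(t-\sigma)$. For $\sigma\in[0,T]$, define $\xi$ and $p$ by requiring, for all $c\in K$, that
\[
\ip{\xi(\sigma)-k}{c}=-\int\chi_\sigma\ip{\psi_k(c)}{a},\qquad\ip{p(\sigma)}{c}=\int\chi_\sigma\ip{\psi_k(c)}{H^\Phi}.
\]

\begin{proof}[Proof of (2)]
The first two bounds are immediate. Let $\psi=\psi_k(c)$ with $|c|\leq1$, and recall that $|Z|\eta=O(E)$. By \eqref{e:kin},
\[
\ip{\xi'}{c}=2\ip{p}{c}+2\int\chi_\sigma\dv\psi(q)+O(\eta^2).
\]
By Lemma \ref{l:test}(iii), the term with $q$ equals $\ip{\cL_Yk}{c}+O(E)$ for a Killing field with $|Y|\leq C\eta$. Since $\cL_Yk=\cL_Y\xi+O(\eta^2)$, this is the first equation.

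By Lemma \ref{l:test}(i), the last integral in \eqref{e:tan} is $O(E)$. So
\[
\ip{p'+(m-1)p}{c}=\int_N\ip{\psi}{Z(g_k)}-\int\chi_\sigma\ip{L^*\psi}{a}+O(E).
\]
By Lemma \ref{l:test}(ii) and \eqref{e:dual}, up to errors $O(E)$ we have
\[
-\int\chi_\sigma\ip{L^*\psi}{a}=\ip{\xi-k}{c'}=\int_N\ip{L^*\psi}{\partial_{\xi-k}\,g_k}=\int_N\ip{\psi}{Z(g_\xi)-Z(g_k)} .
\]
Thus $\ip{p'+(m-1)p}{c}=\int_N\ip{\psi}{Z(g_\xi)}+O(E)$. The second equation now follows from \eqref{e:Z}.
\end{proof}

\section{Proving property (3)}\label{s:compare}

We will use an elementary estimate along $X$. At a good scale, if $0<T_1<T_2\leq5T$ and $F$ is Lipschitz with $|F|\leq C$, then
\begin{equation}\label{e:extend}
\int_{|t|\leq T_2}F^2\leq C\int_{|t|\leq T_1}F^2+C\int_{|t|\leq T_2}\big(|XF|^2+(w-1)^2\big).
\end{equation}
To see this, integrate $\dv(\vartheta(t)F^2X)$, where $\vartheta(\pm T_2)=0$ and $\vartheta'=1$ for $|t|>T_1$. Then use that $F^2\leq2wF^2+C(w-1)^2$.

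\begin{proof}[Proof of (3)]
Center $t$ at $\tau+T$, and write $\eta$ for $\eta+\bar\eta$. Both charts are defined on $\{|t|\leq3T\}$. For $\gamma\in\cG$, replacing $(\Phi,k)$ by $(\gamma\circ\Phi,\gamma_*k)$ replaces $(\xi,p)$ by $(\gamma_*\xi,\gamma_*p)$. We may therefore assume that the identity minimizes
\[
\delta=|\bar k-\gamma_*k|+\|\dist(\bar\Phi,\gamma\circ\Phi)\|_{L^2(|t|\leq2T)}
\]
over $\cG$. By (1), as the scale grows and the charts become small, $\Psi$ and $\bar\Psi$ converge to isometries that preserve $t$. These differ by an element of $\cG$. So $\delta$ is small. By the Lipschitz bounds, $\bar\Phi=\exp_\Phi Y$ for a uniformly small section $Y$ of $\Phi^*TN$.

Fix an embedding $u_0$ of $N$ in Euclidean space and let $W=u_0\circ\bar\Phi-u_0\circ\Phi$. Since $\Delta(u_0\circ\Phi)=(\Delta_{g_k}u_0)\circ\Phi+O(|a|+|\Delta\Phi|)$, we have $\|\Delta W\|_{L^2(|t|\leq2T)}\leq C(\delta+\eta)$. The Caccioppoli inequality bounds $\nabla W$, and hence $\nabla Y$, by $C(\delta+\eta)$ in $L^2$ on any smaller slab.

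After parallel transport from $\bar\Phi$ to $\Phi$, we have $d\bar\Phi=d\Phi+\nabla Y+O(|Y|^2)$. Thus
\[
\bar a=a+2\Sym\ip{\nabla Y}{\nabla\Phi}+\partial_{\bar k-k}\,g_k+O(|Y|^2+|\nabla Y|^2+\delta^2).
\]
By \eqref{e:parts} and Lemma \ref{l:cov}, for any symmetric tensor $\psi$,
\begin{multline}\label{e:compare}
\int\chi\ip{\psi\circ\bar\Phi}{\bar a}-\int\chi\ip{\psi\circ\Phi}{a}\\
=\int_N\ip{\psi}{\partial_{\bar k-k}\,g_k}-2\int\chi\dv\psi(Y)+O(\delta^2+\eta^2).
\end{multline}

We claim that $\delta\leq C\eta$ once $\delta_0$ and the charts are small enough. Otherwise there is a sequence with $\tau\to\infty$, with $|k|+|\bar k|+\eta\to0$, and with $\eta=o(\delta)$. Along a subsequence, $(\bar k-k)/\delta\to c\in K$, and $Y/\delta$ converges in $L^2$ on $\{|t|\leq T\}$ to some $Y_\infty$. Since $\|XW\|_{L^2}\leq C\eta$, the limit $Y_\infty$ does not depend on $t$.

Dividing \eqref{e:compare} by $\delta$ gives $c+\cL_{Y_\infty}g_0=0$. So $c=0$ and $Y_\infty$ is a Killing field. For $\gamma=\exp(\delta Y_\infty)$, we have $|\bar k-\gamma_*k|=o(\delta)$, and $\dist(\bar\Phi,\gamma\circ\Phi)$ is $o(\delta)$ in $L^2$ on $\{|t|\leq T\}$. By \eqref{e:extend}, the same holds on $\{|t|\leq2T\}$. This contradicts minimality and proves the claim.

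Now take $\psi=\psi_k(c)$ in \eqref{e:compare}, and note that $\psi_{\bar k}(c)=\psi+O(\eta)$. By \eqref{e:dual} and Lemma \ref{l:test}(iii), there is a Killing field $Y_0$ with $|Y_0|\leq C\eta$ and
\[
\bar\xi(0)=\xi(T)+\cL_{Y_0}k+O(E+\bar E).
\]
Since $d\bar\Phi-d\Phi$ and $H$ are both $O(\eta)$ in $L^2$, we also have $\bar p(0)=p(T)+O(\eta^2)$. Pulling back by $\exp Y_0$ changes $\xi(T)$ by $\cL_{Y_0}k+O(\eta^2)$ and $p(T)$ by $O(\eta^2)$. This proves (3).
\end{proof}

\section{Proving property (4)}\label{s:exist}

Choose $\lambda_*$ outside the spectrum of $N$ so large that an orthonormal basis of the eigenfunctions with eigenvalues $\lambda_1\leq\dots\leq\lambda_l<\lambda_*$ defines an embedding $u_0:N\to\RR^l$; compare \cite{BBG}. Let $Q_0$ be the diagonal matrix of the $\lambda_j$. Fix $T$ so small that $\omega=\pi/(20T)$ satisfies $\omega^2>\lambda_*$.

Let $\tau_i$ be as in (4). We center $t$ at $\tau_i$, usually omit $i$, and write $d^2=D+v^2$, so that $d\to0$. The slabs $\{|t|\leq1/3\}$ converge to the product with $N$.

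\subsection{Almost invariant eigenfunctions}

\begin{Lem}\label{l:eigen}
Along a subsequence, there are maps $u:\{|t|\leq5T\}\to\RR^l$ and matrices $Q\to Q_0$ such that $u\to u_0$ uniformly, $\ip{\nabla u^j}{\nabla u^{j'}}\to\ip{\nabla u_0^j}{\nabla u_0^{j'}}$ in $L^2$, and
\begin{gather*}
|u|+|\nabla u|\leq C,\qquad|\Delta u+Qu|\leq C(|Xu|+|w-1|),\\
\int\big(|Xu|^2+|\nabla Xu|^2\big)\leq C\,d^2 .
\end{gather*}
The constant $C$ does not depend on the sequence.
\end{Lem}

\begin{proof}
The domain $\Omega=\{|t|<10T\}$ is smooth, since the scale is regular. Let $\phi_1,\dots,\phi_l$ be the first Dirichlet eigenfunctions of $-\Delta\phi=(\omega^2+\lambda)\,w\,\phi$ on $\Omega$, normalized by $\int w\,\phi_j\phi_{j'}=10T\,\delta_{jj'}$.

The first $l$ Dirichlet eigenvalues of the limiting product are $\omega^2+\lambda_j$, with eigenfunctions $\cos(\omega t)\,u_0^j$. By the min-max principle, the $j$-th value of $\lambda$ is at most $\lambda_j+o(1)$. The Poincar\'e and mean value inequalities, applied to $|\phi|$ extended by zero, give $|\phi|\leq C$. Since $-\Delta(100T^2-t^2)=2w$, the maximum principle improves this to $|\phi|\leq C\cos(\omega t)$. The gradient estimate on balls of radius $c\cos(\omega t)$ then gives $|\nabla\phi|\leq C$.

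So a subsequence of the $\phi_j$ converges uniformly to orthogonal Dirichlet eigenfunctions of the product. It follows that the $j$-th value of $\lambda$ tends to $\lambda_j$.

The function $u=\phi/\cos(\omega t)$ is smooth up to $\partial\Omega$. It satisfies $|u|+\cos(\omega t)|\nabla u|\leq C$ and
\begin{equation}\label{e:u}
\Delta u-2\omega\tan(\omega t)\,Xu+\lambda\,w\,u=0 .
\end{equation}
Since $\dv X=0$, we have $\Delta(Xu)=X\Delta u+2\dv(H\nabla u)$. Therefore $\dot u=Xu$ satisfies
\begin{align*}
\Delta\dot u-2\omega\tan(\omega t)\,X\dot u={}&\big(2\omega^2\sec^2(\omega t)-\lambda\big)\,w\,\dot u\\
&-2\lambda\,u\,H(X,X)+2\dv(H\nabla u).
\end{align*}
Multiply by $\cos^2(\omega t)\,\dot u$ and integrate over $\Omega$. There are no boundary terms, and $\lambda<\omega^2$, so
\[
\int\big(\cos^2(\omega t)|\nabla\dot u|^2+\omega^2w\,\dot u^2\big)\leq C\int|H|\,\big(\sqrt w\,|\dot u|+\cos(\omega t)|\nabla\dot u|\big).
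\]
The left-hand side is thus $O(D)$. On $\{|t|\leq5T\}$ we have $\dot u^2\leq2w\dot u^2+C(w-1)^2$, so \eqref{e:w} gives the integral estimate. The pointwise estimate follows from \eqref{e:u}.

Finally, the vector formed by these $l$ functions converges to the image of $u_0$ under an orthogonal matrix that commutes with $Q_0$. We apply the inverse matrix to it.
\end{proof}

\subsection{Smooth models}
Let $\pi$ be the nearest point projection from a neighborhood of $u_0(N)$ to $N$, and set $\Phi=\pi\circ u$.

Let $z=(k,O)$ range over a small closed ball about $0$ in $K\times\RR^{l\times l}$. Let $\Pi_k$ be the projection onto the eigenfunctions of $g_k$ with eigenvalue below $\lambda_*$, and put $\tilde u_z=(I+O)\,\Pi_ku_0$. Then $\Delta_{g_k}\tilde u_z+Q_z\tilde u_z=0$ for a matrix $Q_z$. The map $\varphi_z=\pi\circ\tilde u_z$ is a diffeomorphism close to the identity. Define
\[
\bar g_z=(\varphi_z)_*g_k,\qquad\bar u_z=\tilde u_z\circ\varphi_z^{-1}.
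\]
Then $\pi\circ\bar u_z$ is the identity and $\Delta_{\bar g_z}\bar u_z+Q_z\bar u_z=0$. Set $a=\Gamma-\bar g_z^{-1}\circ\Phi$, $\nu=u-\bar u_z\circ\Phi$, and
\[
\epsilon(z)^2=\int_{|t|\leq5T}\big(|a|^2+|\nu|^2\big)+|Q-Q_z|^2 .
\]
Note that $\nu$ is normal to $u_0(N)$ at $\Phi$, and that $\epsilon(0)\to0$.

The tension field of $\Phi$, as a map to $(N,\bar g_z)$, is $d\pi(\Delta u)+\nabla d\pi(\nabla u,\nabla u)$. The same expression vanishes for $\bar u_z$. Subtracting the two gives
\[
|\Delta\Phi|\leq C\big(|a|+|\nu|+|\nabla\nu|+|Q-Q_z|+|Xu|+|w-1|\big).
\]
The same bound holds for $|\Delta\nu|$, because
\[
\Delta\nu=(\Delta u+Qu)-Q\nu-(Q-Q_z)\,\bar u_z-\ip{\nabla^2\bar u_z}{a}-d\bar u_z(\Delta\Phi).
\]
By the Caccioppoli inequality, $\int_\Sigma(|\nabla\nu|^2+|\Delta\Phi|^2)\leq C(\epsilon(z)^2+d^2)$.

Consequently, $(\varphi_z^{-1}\circ\Phi,k,\eta)$ is a chart with $\eta^2=\epsilon(z)^2+d^2$, for a constant $C_0$ that does not depend on the sequence. The results of Section \ref{s:ident} are invariant under diffeomorphisms of $N$, so we may use them for $(\Phi,\bar g_z)$.

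Let $\delta_i=\sqrt{\epsilon(0)}+1/i$, and choose $z$ to minimize $\epsilon(z)+\delta_i|z|$. Then $z\to0$ and $\epsilon=\epsilon(z)\to0$. We will show that these charts satisfy (4).

\subsection{The bound for $s$}
Write $\xi=\xi(0)$. Since $|\xi-k|\leq C\eta$ and $|\nabla f(k)|\leq C(s+\eta)$, we may replace $f(k)$ by $f(\xi)$ in \eqref{e:trace}. We claim that
\begin{equation}\label{e:sbound}
s+|v|\leq C\big(\epsilon^2+D+\Lambda+|f(\xi)|\big).
\end{equation}
In case (a), this follows from \eqref{e:trace} and $v\geq-C\Lambda$, after absorbing $\eta\sqrt s$ and $v^2$.

In case (b), it suffices by \eqref{e:trace} to show that $s\leq C\eta^2$. By Anderson's theorem, \cite{A}, the slabs converge in $C^{1,1/2}$. Elliptic estimates then give $C^1$ convergence of $t$ and $u$, so $\varrho\to0$ uniformly. Pair \eqref{e:bochner} with $\chi_0a$, integrate by parts and absorb. This gives
\[
\int\chi_0|\nabla a|^2\leq C\big(s\sup|a|+\eta^2+|Z|\eta\big)=o(s)+O(\eta^2).
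\]
The differential $d\Psi$ is now uniformly invertible. So the Koszul formula bounds $|\nabla d\Phi|$ by $C(|\nabla a|+|\nabla q|+|H|)$. Also $P\leq D\,\tg$ on $\Sigma$. Hence $s\leq o(s)+C\eta^2$, which proves \eqref{e:sbound}.

\subsection{The blow-up argument}
By \eqref{e:sbound}, it remains to show that $\epsilon^2\leq C(D+\Lambda+|f(\xi)|)$. Suppose instead that $D+\Lambda+|f(\xi)|=o(\epsilon^2)$ along a subsequence. Then
\[
s+|v|\leq C\epsilon^2,\qquad d=o(\epsilon),\qquad|Z|\leq C\epsilon .
\]
Since $|\nabla a|\leq C|\nabla d\Phi|$, both $a/\epsilon$ and $\nu/\epsilon$ are bounded in $W^{1,2}$ on $\{|t|\leq3T\}$. Passing to a subsequence, they converge in $L^2$ on $\{|t|\leq2T\}$ to limits $-h$ and $\nu_\infty$. We may also assume that $(Q-Q_z)/\epsilon\to Q'$ and, by \eqref{e:Z}, that $Z/\epsilon\to Z'\in K$.

By \eqref{e:Xa} and Lemma \ref{l:eigen}, the derivatives of $a$ and $\nu$ along $X$ are $O(d)$ in $L^2$. So $h$ and $\nu_\infty$ do not depend on $t$. Moreover, $\nu_\infty$ is normal to $u_0(N)$.

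Dividing \eqref{e:tan} by $\epsilon$ gives $Z'+Lh=0$. Pairing with $K$ shows that $Z'=0$. By \eqref{e:kernel}, $h=k'+\cL_Yg_0$ with $k'\in K$.

Next, let $\phi\in C^\infty(N)$ and test the equation for $u$ with $\chi\,\phi\circ\Phi$. This gives
\[
\int\chi\big(\ip{\nabla u}{\nabla(\phi\circ\Phi)}-Qu\,\phi\big)=O(d).
\]
Substitute $u=\bar u_z\circ\Phi+\nu$, and integrate the term with $\nabla\nu$ by parts. The function $\ip{d\bar u_z}{d\phi}-Q_z\bar u_z\,\phi$ has integral zero on $(N,\bar g_z)$, and we apply Lemma \ref{l:cov} to it. After dividing by $\epsilon$, we get in the limit
\begin{multline}\label{e:lin}
\int_N\Big(-h(\nabla u_0,\nabla\phi)+\tfrac12(\tr h)\big(\ip{du_0}{d\phi}-Q_0u_0\,\phi\big)\\
-\nu_\infty\,\Delta\phi-(Q_0\nu_\infty+Q'u_0)\,\phi\Big)=0 .
\end{multline}
This says that $(h,\nu_\infty,Q')$ solves the linearization of $\Delta_{\bar g}\bar u+Q\bar u=0$ at $(g_0,u_0,Q_0)$.

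We show that this triple is tangent to the family of models. One solution of \eqref{e:lin} is $(\cL_Yg_0,Yu_0,0)$. Another is the derivative $(k',u_1,Q_1)$ of $(g_k,\tilde u_z,Q_z)$ at $z=0$ in the direction $(k',0)$. Subtracting both gives
\[
(\Delta+Q_0)(\nu_\infty-Yu_0-u_1)=-(Q'-Q_1)\,u_0 .
\]
Hence $\nu_\infty-Yu_0-u_1=O'u_0$ for a matrix $O'$, and $Q'-Q_1=O'Q_0-Q_0O'$.

Thus, in the direction $z'=(k',O')$, the derivative of $\tilde u_z$ is $\nu_\infty-Yu_0$ and that of $Q_z$ is $Q'$. Since $\nu_\infty$ is normal, the derivative of $\varphi_z$ is $-Y$. So the derivative of $(\bar g_z,\bar u_z,Q_z)$ in the direction $z'$ is $(h,\nu_\infty,Q')$.

It follows that, for the parameter $z+\epsilon z'$, the difference $Q-Q_{z+\epsilon z'}$ is $o(\epsilon)$, and $a$ and $\nu$ are $o(\epsilon)$ in $L^2$ on $\{|t|\leq2T\}$. By \eqref{e:extend}, they are $o(\epsilon)$ on $\{|t|\leq5T\}$ as well. The choice of $z$ now gives
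\[
\epsilon\leq\epsilon(z+\epsilon z')+\delta_i\,\epsilon\,|z'|=o(\epsilon),
\]
a contradiction. This proves (4) and completes the proof of Theorem \ref{t:main}.\qed

\section{Sharpness}\label{s:sharp}

\subsection{Paths of Einstein metrics}
For each $m\geq4$, there is a closed manifold $N^m$ that bounds a compact manifold and carries a smooth path $g_\sigma$, $\sigma\in[0,1]$, of pairwise non-isometric metrics with $\Ric=(m-1)\,g_\sigma$.

For $m=4$, take the del Pezzo surfaces of degree four. They are K\"ahler-Einstein, \cite{T}, and have no holomorphic vector fields, so the metric varies smoothly with the complex structure. Their moduli space has positive dimension, and isometries between them are holomorphic or antiholomorphic. The underlying manifold is orientable with Euler characteristic $8$. Its Stiefel-Whitney numbers therefore vanish, and it bounds.

For $m=5$, take the Sasaki-Einstein metrics on the anticanonical circle bundles of these surfaces. These bound disk bundles. Their cones have holonomy $SU(3)$, so an isometry between two of them descends to the surfaces. For $m\geq6$, take the products of the surfaces with a round sphere. In each case we scale to get the right Einstein constant.

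The dimension of the space of Killing fields of $g_\sigma$ is constant on some subinterval. There the decomposition \eqref{e:kernel} of $\partial_\sigma g_\sigma$ depends smoothly on $\sigma$. After restricting to this subinterval and pulling back by diffeomorphisms, we may assume that $\partial_\sigma g_\sigma$ is trace-free and divergence-free.

\subsection{The examples}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
Let $\tau=\log\rho$. For large $\rho$, consider the metric
\[
g=d\rho^2+\rho^2e^{-2x(\tau)}g_{\sigma(\tau)},\qquad\sigma(\tau)=\sin^2\Big(\int^\tau\varsigma\Big),
\]
and extend it over a compact filling. We will choose $\varsigma>0$ and $x\geq0$ so that they tend to zero with their derivatives, while $\int^\infty\varsigma=\infty$. Then the tangent cones at infinity are exactly the cones over the metrics $g_\sigma$. Also $r=\rho+O(1)$.

Put $W=-x'I+\frac12\sigma'g_\sigma^{-1}\partial_\sigma g_\sigma$. The mixed components of the Ricci tensor vanish, because $\dv W=d\tr W=0$. The others are
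\begin{align*}
\rho^2\Ric(\partial_\rho,\partial_\rho)&=-\tr W'-\tr W-|W|^2,\\
\rho^2\Ric|_{TN}&=(m-1)(e^{2x}-1)I-(m-1)W-W'-(\tr W)(I+W).
\end{align*}
For a function $\tilde\kappa$, let $\tilde\kappa_*(\tau)$ be its average over $[\tau+1,\tau+2]$ against a fixed smooth bump function. Let $\epsilon>0$ be small.

Suppose first that $\int^\infty\kappa=\infty$, and let $\tilde\kappa=\min\{\kappa,\tau^{-1}\}$. Its integral also diverges. Indeed, either $\tilde\kappa=\kappa$ eventually, or by monotonicity $\int_{\tau/2}^\tau\tilde\kappa\geq\frac12$ for arbitrarily large $\tau$. Take $\varsigma=\epsilon\tilde\kappa_*$ and $x=0$. Then
\[
\rho^2|\Ric|\leq C(\varsigma+|\varsigma'|)\leq C\epsilon\,\kappa(\tau+1).
\]
For small $\epsilon$, this gives the curvature bound in (b).

Suppose next that $\int^\infty\tau\kappa=\infty$, and let $\tilde\kappa=\min\{\kappa,\tau^{-2}\}$. In the same way, $\int^\infty\tau\tilde\kappa=\infty$. Take $\varsigma=\epsilon\int_\tau^\infty\tilde\kappa_*$, so that $\int^\infty\varsigma=\infty$. Since $\tilde\kappa(u)\leq\min\{\kappa(\tau+1),u^{-2}\}$ for $u\geq\tau+1$, we have $\varsigma\leq2\epsilon\sqrt{\kappa(\tau+1)}$. Hence
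\[
\varsigma^2+|\varsigma'|+|\varsigma''|\leq C\epsilon\,\kappa(\tau+1).
\]
Take $x=C_2\,\varsigma$, with $C_2$ so large that $(e^{2x}-1)I\geq\frac12\sigma'g_\sigma^{-1}\partial_\sigma g_\sigma$. Since $\tr W=-mx'$, all the remaining terms in the Ricci tensor are $O(\varsigma^2+|\varsigma'|+|\varsigma''|)$. Thus $\rho^2\Ric\geq-C\epsilon\,\kappa(\tau+1)$. For small $\epsilon$, this gives the curvature bound in (a).
\end{proof}

\end{document}
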